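\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setenumerate{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hof}{\mathrm{Hof}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\wt}{\widetilde}

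\title{The growth rate of the spectral norm on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alizadeh and Shelukhin proved that the iterates of a non-trivial Hamiltonian diffeomorphism $\phi$ of a closed surface of positive genus keep a positive distance from the identity in the spectral norm $\gamma$. We determine the rate at which they move away. In positive characteristic, and for every $\phi$, the largest $\rho$ such that $\gamma(\phi^k)\geq \rho k$ for all $k$ is the difference of the actions of two fixed points of $\phi$, selected by a minimax in the Floer complex of $\phi$ alone. Over every field the rate is positive on an open and dense set. When $k$ is a power of the characteristic we also bound $\gamma(\phi^k)$ from below by $k/(2k-1)$ times the spectral norm of $\phi$ on the universal cover, and we show that this constant is optimal.

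The proofs use a power operation on Floer classes of degree one, applied to the circle at infinity of the universal cover.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic principle of Aubry--Mather theory, going back to Morse and Hedlund, says that in dimension two a closed minimizer remains a minimizer when it is iterated; see \cite{Ba}. The long-time behaviour of the minimal action can therefore be read off at time one. We find a counterpart of this principle for arbitrary Hamiltonian diffeomorphisms of surfaces, with no twist or convexity assumption, and use it to measure how far the iterates travel from the identity.

Let $(\Sigma,\omega)$ be a closed connected symplectic surface of genus $g\geq 1$, and let $\phi\in\Ham(\Sigma)$ be generated by $H\in C^\infty(\R/\Z\times\Sigma)$. Then $H^{(k)}(t,x)=kH(kt,x)$ generates $\phi^k$ and $\bar H(t,x)=-H(-t,x)$ generates $\phi^{-1}$. Write $c_+(H)$ for the spectral invariant of the fundamental class \cite{Sc}. The spectral norm $\gamma(\phi)=c_+(H)+c_+(\bar H)$ is at most the Hofer norm $\|\phi\|_{\Hof}$, so every lower bound below applies to Hofer's metric too.

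Answering a question of Polterovich \cite{P2} in dimension two, Alizadeh and Shelukhin \cite[Theorem A]{AS} showed that for each $\phi\neq\mathrm{id}$ there is $\delta>0$ with
\begin{equation}\label{eq:AS}
\gamma(\phi^k)\geq\delta\qquad\text{for all }k\geq1.
\end{equation}
For an open and dense set of maps this was known from work of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. It is also shown in \cite{AS} that $\gamma(\phi^k)\to\infty$ if $\phi$ has zero entropy and an essential invariant annulus with non-trivial rotation interval. For autonomous Hamiltonians on surfaces, $c_+$ and its growth rate were computed by Humili\`ere, Le Roux and Seyfaddini \cite{HLS}. Linear Hofer growth of generic autonomous flows is treated in \cite[Chapter 6]{P1}, and that of generic elements of $\wt\Ham$ of certain manifolds in \cite{Ki}.

We strengthen \eqref{eq:AS} in two directions. Unless stated otherwise, coefficients are in $\F=\F_p$, where $p$ is any prime.

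\subsection*{The growth rate}
By subadditivity the asymptotic spectral invariant of Entov and Polterovich \cite{EP} satisfies
\[
\zeta(H):=\lim_{k\to\infty}\frac{c_+(H^{(k)})}{k}=\inf_{k\geq1}\frac{c_+(H^{(k)})}{k}.
\]
A priori it involves periodic orbits of all periods. The universal cover $\wt\Sigma$ is a plane, and its circle at infinity defines a class $u_\infty$ of degree one on $\Sigma$ with local coefficients; see \S\ref{sec:complexes}. Using the spectral invariant of this class, put
\[
s(H)=-c(u_\infty,\bar H).
\]
This number is the action $\A_H(x)$ of a contractible fixed point $x$ of $\phi$. If $H$ is a small Morse function, it is the largest $b$ for which $\{H\geq b\}$ contains a non-contractible loop.

\begin{alphatheorem}\label{thm:A}
For every Hamiltonian $H$ on $\Sigma$ one has $\zeta(H)=s(H)$. Consequently the number $\rho(\phi)=s(H)+s(\bar H)$ satisfies
\[
\gamma(\phi^k)\geq k\rho(\phi)\quad\text{for all }k\geq1,\qquad \lim_{k\to\infty}\frac{\gamma(\phi^k)}{k}=\rho(\phi),
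\]
and $\rho(\phi)=\A_H(x_+)-\A_H(x_-)$ for some contractible fixed points $x_\pm$ of $\phi$. If $\phi$ is non-degenerate, $x_\pm$ can be taken hyperbolic, of Conley--Zehnder index zero.
\end{alphatheorem}

The rate can vanish, for instance if $\phi$ is generated in a small disk, but this is exceptional. For non-degenerate $\phi$, let $\Delta(\phi)$ be the least length of a closed interval that contains the actions of $2g$ distinct contractible fixed points of Conley--Zehnder index zero.

\begin{alphatheorem}\label{thm:B}
With coefficients in any field, every non-degenerate $\phi\in\Ham(\Sigma)$ satisfies $\gamma(\phi^k)\geq k\Delta(\phi)$ for all $k\geq1$. The set of $\phi$ for which there is $\delta>0$ with
\[
\gamma(\phi^k)\geq\delta k\qquad\text{for all }k\geq1
\]
is $C^\infty$-dense in $\Ham(\Sigma)$, and is open in the spectral, Hofer and $C^0$ topologies.
\end{alphatheorem}

\subsection*{The separation constant}
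Our last result has content also when $\rho(\phi)=0$. Define $\wt\gamma$ in the same way as $\gamma$, but allow Floer chains on $\wt\Sigma$ that are not invariant under deck transformations. We will see that $\wt\gamma\leq\gamma\leq5\wt\gamma$.

\begin{alphatheorem}\label{thm:C}
If $k$ is a power of $p$, then every $\phi\in\Ham(\Sigma)$ satisfies
\[
\gamma(\phi^k)\geq\wt\gamma(\phi^k)\geq\frac{k}{2k-1}\,\wt\gamma(\phi).
\]
The constant is optimal: for all $k\geq2$ and $\epsilon>0$ there is $\phi$ with $\gamma(\phi^k)<(\frac{k}{2k-1}+\epsilon)\wt\gamma(\phi)$.
\end{alphatheorem}

The closest earlier estimate is an inequality of Shelukhin and Wilkins, in the form given in \cite{Sh}. On surfaces it yields $\gamma(\phi^p)\geq\frac{p}{4p-3}\gamma(\phi)$.

\begin{remark}
We have not proved Theorem \ref{thm:C} for other $k$, nor with $\gamma(\phi)$ on the right. In particular, when $\rho(\phi)=0$ we recover \eqref{eq:AS} only along powers of $p$. The operation that we use exists only for prime powers.
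\end{remark}

\begin{question}
Is $\gamma(\phi^k)\geq\frac{k}{2k-1}\gamma(\phi)$ for all $k$? Is $\gamma(\phi^k)-k\rho(\phi)$ bounded in $k$?
\end{question}

\subsection*{Outlines of the proofs}
For a power $N$ of $p$, a cycle in the space of $N$-point configurations in $\C$ defines an operation $Q$ from Floer cochains of degree one for $\phi$ to those for $\phi^N$. It multiplies actions by $N$. This is a Floer version of F.~Cohen's top operation \cite{Co}; see \cite{AGV,Se2} for related structures. The use of power operations to compare a map with its iterates comes from \cite{Se1,SZ,Sh}. The operations in those papers multiply degrees, and returning to the original degree costs action. The operation $Q$ preserves the degree.

\subsubsection*{Theorems \ref{thm:A} and \ref{thm:B}}
Applying $Q$ to $u_\infty$ and to $H^1(\Sigma;\F)$ gives the lower bounds. For the upper bound, we cut the unit on $\wt\Sigma$ into pieces of bounded size whose coboundaries have action at most $s(H)$, and expand its $N$-th power into monomials in these pieces. A monomial with few distinct factors can be localized in a disk of bounded area. A monomial with many distinct factors contains one of small multiplicity. In both cases it can be replaced by a cochain of action at most $Ns(H)+o(N)$.

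\subsubsection*{Theorem \ref{thm:C}}
We join an optimal representative of the point class to infinity by an optimal ray, and find a closed curve which crosses the ray at a saddle. Applying $Q$ to the ray and to the curve gives two inequalities, from which the action of the saddle can be eliminated.

\subsection*{Organization of the paper}
Section \ref{sec:floer} fixes notation and proves two estimates for Floer complexes with local coefficients. Section \ref{sec:operation} constructs $Q$, and Section \ref{sec:localization} contains the localization argument. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:AB}, and Theorem \ref{thm:C} in Section \ref{sec:C}.

\section{Hamiltonian Floer theory with local coefficients}\label{sec:floer}

\subsection{The complexes}\label{sec:complexes}
All orbits are contractible. The action of an orbit $x$ with capping $\bar x$ is $\A(x)=\int H_t(x(t))\,dt-\int_{\bar x}\omega$. Call $H$ \emph{generic} if all its iterates are non-degenerate and distinct one-periodic orbits have distinct actions. Generic Hamiltonians are $C^\infty$-dense.

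We grade by $|x|=1-\mathrm{CZ}(x)$, so that the maxima, saddles and minima of a small Morse function have degrees $0$, $1$ and $2$. An orbit of degree one is hyperbolic, and its iterates have degree one. For a local system $M$ of $\F$-vector spaces and a non-degenerate $H$, the complex $\CF^*(H;M)$ has one copy of the fibre of $M$ for each orbit. Its differential $d$ raises the degree and lowers the action, and its cohomology is $H^*(\Sigma;M)$, naturally in $M$. The action $\A(v)$ of a cochain is the largest action of an orbit that occurs in it. This takes finitely many values, whatever the rank of $M$.

Put $G=\pi_1(\Sigma)$. Let $L$ be the local system of all $\F$-valued functions on the fibres of $\wt\Sigma\to\Sigma$. Let $K\subset L$ consist of the finitely supported functions, and put $E=L/K$. Thus $\CF(H;L)$ consists of arbitrary formal sums of lifted orbits, $\CF(H;K)$ of the \emph{finite} sums, and $\CF(H;\F)$ of the $G$-invariant sums. We have
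\[
H^*(\Sigma;L)=H^*(\R^2)=\F\cdot1_L,\qquad H^*(\Sigma;K)=H_c^*(\R^2)=\F\cdot\pt,
\]
with $|1_L|=0$ and $|\pt|=2$. The connecting map $H^1(\Sigma;E)\to H^2(\Sigma;K)$ is an isomorphism, and we define $u_\infty$ to be the preimage of $\pt$.

Reversal of orbits gives a pairing
\[
\langle\ ,\ \rangle:\CF^i(H;K)\times\CF^{2-i}(\bar H;L)\to\F.
\]
It identifies the second space with the dual of the first, and the differentials are adjoint up to sign. The same holds with $K$ and $L$ interchanged. Reversal negates actions, so
\begin{equation}\label{eq:pairing}
\langle v,w\rangle\neq0\quad\Longrightarrow\quad\A(v)+\A(w)\geq0.
\end{equation}

\subsection{Spectral invariants}\label{sec:spectral}
For $0\neq a\in H^*(\Sigma;M)$, let $c(a,H)$ be the least action of a cocycle representing $a$. Then $c_+(H)=c(1,H)$, and we put
\[
\wt c(H)=c(1_L,H)\leq c_+(H),\qquad\wt\gamma(\phi)=\wt c(H)+\wt c(\bar H).
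\]
As $\Ham(\Sigma)$ is simply connected, these invariants depend only on $\phi$ once $H$ is normalized. The following facts are standard \cite{Sc,FGS}, and their proofs do not depend on the coefficients.
\begin{enumerate}
\item $c(a,H)$ is $1$-Lipschitz in the $C^0$-norm of $H$, and so extends to all $H$. It is always the action of an orbit, which has degree $|a|$ if $H$ is non-degenerate.
\item The pair-of-pants product is defined for any pairing of local systems and does not raise the total action. In particular $c_+(H)+c(a,\bar H)\geq c(a,0)=0$.
\item If the support of $H$ is displaced by $\psi\in\Ham(\Sigma)$, then $c_+(H)\leq\|\psi\|_{\Hof}$.
\item If $H$ is autonomous and $C^2$-small, then $\wt c(H)=\max H$.
\end{enumerate}
The class $\pt$ has no representative of action less than $-b$ exactly when some cocycle in $\CF^0(H;L)$ of action at most $b$ pairs non-trivially with it. Hence
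\begin{equation}\label{eq:duality}
\wt c(H)=-c(\pt,\bar H).
\end{equation}

The next lemma is a version of the boundary depth bound of Kislev and Shelukhin \cite{KS}.

\begin{lemma}\label{lem:depth}
Let $H$ be non-degenerate and $M\in\{K,L\}$. Every coboundary $v\in\CF(H;M)$ has a primitive of action at most $\A(v)+\wt\gamma(\phi)$.
\end{lemma}

\begin{proof}
Both $K$ and $L$ are modules over $L$ under the pointwise product. Multiply $v$ by an optimal representative of $1_L$ for $\bar H$, and then by one for $H$. The first product lies in the filtered cohomology of the zero Hamiltonian, which injects into the total cohomology. So it vanishes at level $\A(v)+\wt c(\bar H)+\epsilon$, for any $\epsilon>0$. By associativity and the same injectivity, the composite is the map induced by raising the level by $\wt\gamma(\phi)$. Thus $v$ bounds at level $\A(v)+\wt\gamma(\phi)+\epsilon$. There are finitely many actions, so $\epsilon$ can be dropped.
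\end{proof}

\subsection{Descent from the universal cover}

\begin{lemma}\label{lem:descent}
For all $H$ and $m\geq1$ one has $c_+(H^{(m)})\leq m\,\wt c(H)+2\wt\gamma(\phi)$. In particular $\zeta(H)\leq\wt c(H)$ and $\gamma\leq5\wt\gamma$.
\end{lemma}

\begin{proof}
By continuity we may take $H$ generic. Triangulate $\Sigma$ and let $C_*$ be the simplicial chain complex of $\wt\Sigma$. This is a free resolution of $\F$ over $\F[G]$, of length two. For a non-degenerate $F$, each action sublevel of $\CF(F;L)$ is a finite sum of copies of the coinduced module $\F^G$. Therefore
\[
\CF(F;\F)=\CF(F;L)^G\longrightarrow\mathrm{Hom}_G(C_*,\CF(F;L))
\]
is a quasi-isomorphism on each sublevel. To prove $c_+(F)\leq b$, it thus suffices to find an equivariant chain map $C_*\to\CF^{-*}(F;L)$ which sends vertices to representatives of $1_L$ and whose values have action at most $b$.

We first build such a map $U$ for $H$, one $G$-orbit of simplices at a time. Send the vertices to representatives of $1_L$ of action $\wt c(H)$. The image of the boundary of an edge, and then of a triangle, is a coboundary. By Lemma \ref{lem:depth} we can extend $U$ so that its values on $i$-simplices have action at most $\wt c(H)+i\wt\gamma(\phi)$. Now compose the iterated Alexander--Whitney map $C_*\to C_*^{\otimes m}$ with $U^{\otimes m}$ and with the $m$-fold product. In each term the dimensions of the $m$ simplices add up to at most two, which gives the bound.
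\end{proof}

\section{A power operation in degree one}\label{sec:operation}

In this section $N>1$ is a power of $p$, and $H$ and $H^{(N)}$ are non-degenerate.

\subsection{Configuration spaces}
The symmetric group $S_N$ acts freely on the space of ordered $N$-tuples of distinct points of $\C$. Let $X$ be a compact invariant submanifold with boundary onto which this space equivariantly deformation retracts. Give $X$ an invariant smooth triangulation. For a cochain complex $V$ put
\[
\cP(V)=C_*(X;\F)\otimes_{S_N}V^{\otimes N},
\]
where $C_j$ has degree $-j$ and $S_N$ acts with Koszul signs. As $C_*(X;\F)$ is a bounded complex of free modules, tensoring with it preserves acyclicity, and $\cP$ preserves quasi-isomorphisms.

Let $W=\R^N/\R(1,\dots,1)$. The flat bundle $X\times_{S_N}W$ has a mod $p$ Euler class $\eu\in H^{N-1}(X/S_N;\F^{\sgn})$. We use the following result.

\begin{theorem}[\cite{KHA,BZ}]
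If $N$ is a power of $p$, then $\eu\neq0$.
\end{theorem}

Fix $\zz\in C_{N-1}(X;\F)$ whose image in $C_*(X;\F)\otimes_{S_N}\F^{\sgn}$ is a cycle with $\langle\eu,\zz\rangle=1$.

\subsection{The operation}
For $z\in X$, the polynomial $P_z(w)=\prod(w-z_i)$ maps $S_z=\C\setminus\{z_1,\dots,z_N\}$ to $\C^*$. Write $P_z=e^{2\pi(\tau+it)}$, and pull back Floer's equation from the cylinder:
\begin{equation}\label{eq:floer}
u:S_z\to\Sigma,\qquad(du-X_{H_t}\otimes dt)^{0,1}=0.
\end{equation}
Each $z_i$ is an input for $H$, with local coordinate $P_z$. The point $\infty$ is an output for $H^{(N)}$, with local coordinate the branch of $P_z^{1/N}$ asymptotic to $w$. The connection is flat. A solution with inputs $x_1,\dots,x_N$ and output $y$ has energy $\sum\A(x_i)-\A(y)$, and for fixed $z$ it has index $|y|-\sum|x_i|$.

Since $S_N$ acts freely on $X$, a small generic invariant perturbation makes the moduli spaces over all simplices regular. There is no bubbling, as $\pi_2(\Sigma)=0$, and all solutions lift to $\wt\Sigma$. Counting lifted rigid solutions over simplices, with the usual coherent orientations, defines a chain map
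\[
\Psi:\cP(\CF(H;L))\to\CF(H^{(N)};L).
\]
Over a vertex of $X$ it is the $N$-fold product. It has the following properties.
\begin{enumerate}
\item $\Psi$ does not raise the total action. Indeed, the numbers $\sum\A(x_i)-\A(y)$ form a finite set and the perturbation is arbitrarily small.
\item There are finitely many rigid solutions modulo $G$. So each coefficient of the output depends on finitely many coefficients of the inputs, and the output is finite as soon as one input is. In particular $\Psi$ is also defined with coefficients in $\F$, $K$ and $E$.
\item $\Psi$ commutes up to chain homotopy with continuation maps from $H'$ to $H$. If $H'\geq H$, the continuation maps and the homotopy do not raise the action.
\end{enumerate}
For (iii), pull back the continuation equation by $P_z$ and translate it in $\tau$. In one limit the continuation region breaks off at all the inputs, and in the other at the output. The curvature is $\partial_\tau H\,d\tau\wedge dt$. For a monotone homotopy it has the same sign as on the cylinder, because $P_z$ is holomorphic.

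For a cochain $\theta$ of degree one, define
\[
Q(\theta)=\Psi(\zz\otimes\theta^{\otimes N}).
\]
This has degree $N-(N-1)=1$. The group $S_N$ acts on $\theta^{\otimes N}$ by the sign, so $\partial\zz\otimes\theta^{\otimes N}=0$. Thus every term of $dQ(\theta)$ contains one factor $d\theta$, and
\begin{equation}\label{eq:dQ}
\A(Q\theta)\leq N\A(\theta),\qquad\A(dQ\theta)\leq(N-1)\A(\theta)+\A(d\theta).
\end{equation}
In particular $Q$ preserves cocycles. It also preserves the relation of being cohomologous. To see this, take the abstract complex spanned by two cocycles and a primitive of their difference, and apply $\cP$ to the quasi-isomorphism that identifies the two cocycles.

\subsection{The leading term}
Write $x^N$ for the $N$-fold iterate of an orbit $x$.

\begin{prop}\label{prop:leading}
There are signs $\epsilon_x=\pm1$, indexed by the orbits $x$ of degree one on $\Sigma$, with the following property. If $\theta=\sum\theta_{\tilde x}\tilde x\in\CF^1(H;L)$ has action at most $b$, then
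\[
Q(\theta)=\sum_{\A(\tilde x)=b}\epsilon_x\theta_{\tilde x}\,\tilde x^N+(\text{terms of action}<Nb).
\]
\end{prop}

\begin{proof}
A term of action $Nb$ comes from a solution with $\sum\A(x_i)=\A(y)$. Before perturbation, such a solution has zero energy, so it is $u=\tilde x\circ t$ for a single lifted orbit $\tilde x$. For each $\tilde x$ these solutions form a copy of $X$. By compactness the perturbed solutions are close to them; there is too little energy for breaking. We will show that the linearized operators $D_z$, of index $1-N$, are injective and that their cokernels form the equivariant bundle $X\times W$. The count over $\zz$ is then $\pm\langle\eu,\zz\rangle=\pm1$. Since $\lambda^N=\lambda$ in $\F$, this proves the proposition.

Trivialize $x^*T\Sigma$ by a capping. Then $D_z$ is the pull-back of $\partial_\tau-A$, where $A$ is the asymptotic operator of $x$. By \cite[\S3]{HWZ}, the eigenfunctions of $A$ vanish nowhere, their winding number is non-decreasing in the eigenvalue, and each winding number occurs with multiplicity two. As $\mathrm{CZ}(x)=0$, the two eigenvalues of winding number zero satisfy $\lambda_-<0<\lambda_+$. Let $v$ be an eigenfunction for $\lambda_-$, and let $\eta$ be the pull-back to $S_z$ of $e^{\lambda_-\tau}v(t)$. It solves the linearized equation, decays at the output and grows at each input.

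Enlarge the domain of $D_z$ by the $N$ sections obtained by cutting off $\eta$ to neighbourhoods of the inputs. The resulting operator $D_z^+$ has index one, and $\eta$ lies in its kernel. A non-zero element of $\ker D_z^+$ has winding number $\geq0$ at each input and $\leq0$ at the output. Its zeros count positively, and their number is the winding number at the output minus the sum of those at the inputs. So its winding number at the output is zero, which means that it is asymptotic there to a non-zero multiple of $\eta$. Hence $\ker D_z^+=\R\eta$ and $D_z^+$ is onto. In the equivariant exact sequence
\[
0\to\ker D_z\to\R\eta\to\R^N\to\operatorname{coker}D_z\to0
\]
the section $\eta$ maps to $(1,\dots,1)$. Thus $\ker D_z=0$ and $\operatorname{coker}D_z=W$.
\end{proof}

\begin{corollary}\label{cor:nonzero}
For $M\in\{\F,E\}$, the operation $Q$ takes non-zero classes in $H^1(\Sigma;M)$ to non-zero classes.
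\end{corollary}

\begin{proof}
By continuation we may assume that $H$ is a Morse function with all saddles on one level, so small that the Floer complexes of $H$ and $NH$ both equal its Morse complex. By Proposition \ref{prop:leading}, $Q$ then multiplies each saddle $x$ by $\epsilon_x$. This is a linear involution which preserves cocycles and coboundaries, so it is bijective on cohomology.
\end{proof}

\subsection{A universal primitive}\label{sec:primitive}
Let $V$ be the complex with basis $D$, $\sigma$, where $|D|=0$ and $dD=\sigma$. Since $\cP(V)$ is acyclic, we can fix $w\in\cP(V)$ of degree zero with $dw=\zz\otimes\sigma^{\otimes N}$. A cochain $f\in\CF^0(H;L)$ defines a chain map $V\to\CF(H;L)$ by $D\mapsto f$. Push $w$ forward by this map, apply $\Psi$, and call the result $\Pi(f)$. Then
\begin{equation}\label{eq:Pi}
d\Pi(f)=Q(df).
\end{equation}

\begin{lemma}\label{lem:unit}
If $f$ is a cocycle representing $1_L$, then $\Pi(f)$ represents $\pm1_L$.
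\end{lemma}

\begin{proof}
As $df=0$, only the component $w_0\otimes D^{\otimes N}$ of $w$ contributes, where $w_0\in C_0(X;\F)$. We must show that the augmentation of $w_0$ is $\pm1$. The complex $V^{\otimes N}$ is the augmented cochain complex of the simplex with $N$ vertices, whose boundary is the sphere $S(W)$. So it is the exact sequence
\[
0\to\F\to C^0(S(W))\to\dots\to C^{N-2}(S(W))\to\F^{\sgn}\to0.
\]
Its iterated connecting map $H_{N-1}(X/S_N;\F^{\sgn})\to H_0(X/S_N;\F)$ is the Gysin map of the sphere bundle, which is the cap product with $\pm\eu$. The components of the equation $dw=\zz\otimes\sigma^{\otimes N}$ form the zig-zag that computes this map on $\zz$. Hence $[w_0]=\pm\langle\eu,\zz\rangle=\pm1$.
\end{proof}

\section{Localization of finite cocycles}\label{sec:localization}

Fix a generic $H$, a regular almost complex structure $J$, and a metric of constant curvature on $\Sigma$. Lift them to $\wt\Sigma$.

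\subsection{Confinement of trajectories}

\begin{lemma}\label{lem:confine}
For every $\Lambda>0$ there is $R>0$ with the following property. Let $\tilde x$ be a lifted orbit of $H$, and let $B$ be the ball of radius $R$ about $\tilde x(0)$. Suppose that $u:\R\times S^1\to\wt\Sigma$ solves a Floer or continuation equation whose data equal $(H,J)$ over $B$, has energy at most $\Lambda$, and tends to $\tilde x$ at $-\infty$. Then the image of $u$ lies in $B$.
\end{lemma}

\begin{proof}
We use two estimates. First, the part of the graph of $u$ in $[\tau-3,\tau+3]\times S^1\times B$ is a holomorphic curve for a structure of bounded geometry, and its area is bounded in terms of $\Lambda$. By the monotonicity lemma \cite{Si} there is $r=r(\Lambda)$ such that $u([\tau-2,\tau+2]\times S^1)$ lies within distance $r$ of $u(\tau,0)$, provided that the $r$-ball about that point lies in $B$.

Second, choose disjoint thin tubes about the graphs of the lifted orbits in $S^1\times\wt\Sigma$, invariantly under $G$. By compactness modulo $G$ there is $\epsilon>0$ such that a solution for $(H,J)$ on $[\tau-1,\tau+2]\times S^1$ of energy less than $\epsilon$ stays in one tube over $[\tau,\tau+1]$.

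Now follow $u$ from $-\infty$ in unit steps, as long as $u(\tau,0)$ is at distance more than $r$ from $\partial B$. The second estimate applies to all but at most $3\Lambda/\epsilon$ of the steps. Each exceptional step moves $u(\tau,0)$ by at most $r$, and each run of other steps stays in a single tube. So the distance travelled is bounded in terms of $\Lambda$, and any $R$ that exceeds this bound by $3r$ will do.
\end{proof}

\subsection{Fillings of bounded depth}
For degree-one cocycles $\sigma_j$, the multilinear expansion of $Q(\sum_j\sigma_j)$ is a sum $\sum_\alpha Q_\alpha$. Here $\alpha=(\alpha_j)$ is a multi-index with $\sum\alpha_j=N$, and $Q_\alpha$ collects the terms in which $\sigma_j$ occurs $\alpha_j$ times. Each $Q_\alpha$ is a cocycle. The point of the next statement is that $A_m$ does not depend on $N$.

\begin{prop}\label{prop:local}
Let $\mathcal S$ be a finite set of cocycles in $\CF^1(H;K)$ of action at most $b$. For each $m$ there is $A_m$ with the following property. If $\sigma_1,\dots,\sigma_m$ are scalar multiples of translates of elements of $\mathcal S$, then for every power $N$ of $p$, each $Q_\alpha$ has a finite primitive of action at most $Nb+A_m$.
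\end{prop}

\begin{proof}
Step 1. We raise $H$ to a constant far from the $\sigma_j$. Fix $C>\max H$, and consider Hamiltonians on $\wt\Sigma$ of the form
\[
H'=H+\chi\cdot(C-H),\qquad0\leq\chi\leq1,\quad|d\chi|\leq2.
\]
These and their small perturbations are uniformly $C^1$-bounded. Their one-periodic orbits therefore have uniformly bounded length, and hence uniformly bounded action. So a single number $\Lambda$ bounds the energy of all Floer trajectories of all such $H'$, and of all monotone continuation trajectories from $H'$ to $H$.

Let $R$ be given by Lemma \ref{lem:confine}. There is $R_0$, depending only on $R$ and $\mathcal S$, such that the $R$-balls about all the orbits in $\sigma_1,\dots,\sigma_m$ lie in a union $U$ of $m$ closed disks of radius $R_0$. Choose $\chi$ to vanish exactly on $U$ and to equal $1$ outside the $1$-neighbourhood $U^+$ of $U$.

Step 2. We pass to a finite cover, using residual finiteness as in \cite{AS}. Two intersecting metric disks lie in one whose radius is at most the sum of their radii. Hence $U^+$ lies in a union of disjoint closed disks with sum of radii at most $m(R_0+1)$. Their total area is less than a number $a_m$ that depends only on $m$ and $R_0$. Since $G$ is residually finite \cite{He}, this union embeds in a finite cover $\Sigma'$ of $\Sigma$ of area greater than $3a_m$.

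Regard $H'$ as a Hamiltonian on $\Sigma'$, equal to $C$ outside the disks, and let $\phi'$ be its time-one map. Joining the disks by thin bands, we see that $H'-C$ is supported in one disk of area less than $a_m$. Its displacement energy is less than $a_m$. By \S\ref{sec:spectral}(iii), $\gamma(\phi'^N)\leq2a_m$ for all $N$. Now fix $N$, and perturb the data outside $U$ to achieve non-degeneracy and regularity, keeping $H'\geq H$ and $\gamma(\phi'^N)\leq2a_m+1$. Orbits and trajectories contained in $U$ are already non-degenerate and regular.

Step 3. The universal cover of $\Sigma'$ is again $\wt\Sigma$, and passing to $\Sigma'$ changes neither $\CF(H;K)$ nor $\Psi$. By Lemma \ref{lem:confine}, the trajectories of $H'$ that leave an orbit in $\sigma_j$ are exactly those of $H$. So $\sigma_j$ is a cocycle for $H'$. The continuation trajectories from $H'$ to $H$ that leave such an orbit are also trajectories of $H$, and those of index zero are constant. So the continuation map fixes $\sigma_j$.

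Form $Q'_\alpha$ from the $\sigma_j$ using $H'$. It has action at most $Nb$, and it is exact because $H^1_c(\R^2)=0$. By Lemma \ref{lem:depth} on $\Sigma'$, it has a finite primitive of action at most $Nb+2a_m+1$. By property (iii) of $\Psi$, continuation takes $Q'_\alpha$ to a cocycle that is cohomologous to $Q_\alpha$ at level $Nb$, and it does not raise the action of the primitive. Thus $A_m=2a_m+1$ works.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Let $M\in\{\F,E\}$ and $0\neq a\in H^1(\Sigma;M)$. Then $\zeta(H)\geq-c(a,\bar H)$ for every $H$.
\end{prop}

\begin{proof}
Both sides are $1$-Lipschitz in $H$, so we may take $H$ generic. By Corollary \ref{cor:nonzero} and \eqref{eq:dQ}, the class $Q(a)$ is non-zero and $c(Q(a),\bar H^{(N)})\leq Nc(a,\bar H)$. By \S\ref{sec:spectral}(ii), $c_+(H^{(N)})\geq-Nc(a,\bar H)$. Divide by $N$ and let $N\to\infty$.
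\end{proof}

\subsection{A partition of the unit}
The ring $\F[G]$ is coherent. For the torus it is Noetherian. In higher genus, $G$ is an amalgam of two free groups over $\Z$, and group algebras of free groups are coherent. So \AA berg's theorem \cite{Ab} applies: an amalgam of coherent rings over a Noetherian subring, over which they are flat, is coherent. It follows that the kernel of a map between finitely generated free $\F[G]$-modules is finitely generated.

\begin{lemma}\label{lem:partition}
Let $H$ be generic, let $b=s(H)$, and let $f$ be a cocycle representing $1_L$. There is a finite set $\mathcal D\subset\CF^0(H;K)$, with $\A(dD)\leq b$ for all $D\in\mathcal D$, such that $f$ is a locally finite sum of scalar multiples of translates of elements of $\mathcal D$.
\end{lemma}

\begin{proof}
Let $Z$ be the kernel of the map
\begin{equation}\label{eq:Z}
d:\CF^0(H;K)\to\CF^1(H;K)/\{\A\leq b\}.
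\end{equation}
Both modules are finitely generated and free, so $Z$ has a finite generating set $\mathcal D$. The sums $\sum_{h\in G,\,D\in\mathcal D}\lambda_{h,D}\,hD$ with arbitrary $\lambda_{h,D}\in\F$ form a subspace $\widehat Z$ of $\CF^0(H;L)$. It is closed in the product topology, being a continuous image of the compact space $\F^{G\times\mathcal D}$.

Suppose that $f\notin\widehat Z$. Then some functional depending on finitely many coordinates, that is, some $\xi\in\CF^2(\bar H;K)$, vanishes on $Z$ but not on $f$. It factors through the map \eqref{eq:Z}. This means that $\xi=d\theta$ for some $\theta\in\CF^1(\bar H;L)$ with $\A(\theta)<-b$. As $\langle f,\xi\rangle\neq0$, the finite cocycle $\xi$ represents a non-zero multiple of $\pt$. So $\theta$ represents a non-zero multiple of $u_\infty$, which contradicts $c(u_\infty,\bar H)=-b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
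Proposition \ref{prop:lower} gives $\zeta(H)\geq s(H)$. We prove the reverse inequality. By continuity we may take $H$ generic. Put $b=s(H)$.

Step 1. Write $f=\sum_jD_j$ as in Lemma \ref{lem:partition}, and put $\sigma_j=dD_j$. Then $\A(\sigma_j)\leq b$, and there is $\ell\geq0$ with $\A(D_j)\leq b+\ell$ for all $j$. Let $N$ be a power of $p$. Expanding multilinearly gives a locally finite sum
\[
\Pi(f)=\sum_\alpha\Pi_\alpha
\]
of finite cochains. Here $\Pi_\alpha$ collects the terms in which $D_j$ and $\sigma_j$ together occur $\alpha_j$ times. The identity \eqref{eq:Pi} comes from an identity in $\cP(V)$, so it holds in each multi-degree: $d\Pi_\alpha=Q_\alpha$.

Step 2. Fix $m\geq1$, and let $A_m$ be given by Proposition \ref{prop:local} for $\mathcal S=d\mathcal D$. We claim that every $Q_\alpha$ has a finite primitive $v_\alpha$ with
\begin{equation}\label{eq:valpha}
\A(v_\alpha)\leq Nb+\max\{A_m,\,N\ell/m\}.
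\end{equation}
If at most $m$ of the $\alpha_j$ are non-zero, this is Proposition \ref{prop:local}. Otherwise $1\leq\alpha_i\leq N/m$ for some $i$. Let $V'$ be the abstract complex with basis $D_i$ and all the $\sigma_j$, with $dD_i=\sigma_i$. The part of $V'^{\otimes N}$ of multi-degree $\alpha$ is a direct sum of tensor products, each of which has an acyclic factor $\langle D_i,\sigma_i\rangle$. So the part of $\cP(V')$ of multi-degree $\alpha$ is acyclic, and the cocycle defining $Q_\alpha$ has a primitive there. Each term of this primitive contains $D_i$ at most $\alpha_i$ times. Its image under $\Psi$ therefore has action at most $Nb+\alpha_i\ell$, which proves the claim.

Step 3. By \eqref{eq:duality} there is a cocycle $\xi\in\CF^2(\bar H^{(N)};K)$ representing $\pt$, of action $-\wt c(H^{(N)})$. By Lemma \ref{lem:unit}, $\langle\Pi(f),\xi\rangle\neq0$. Hence $\langle\Pi_\alpha,\xi\rangle\neq0$ for some $\alpha$. The difference $\Pi_\alpha-v_\alpha$ is a finite cocycle of degree zero, and it is exact because $H^0_c(\R^2)=0$. Thus $\langle v_\alpha,\xi\rangle\neq0$, and \eqref{eq:pairing} gives $\wt c(H^{(N)})\leq\A(v_\alpha)$.

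Step 4. Apply Lemma \ref{lem:descent} to $H^{(N)}$, and use \eqref{eq:valpha}:
\[
N\zeta(H)=\zeta(H^{(N)})\leq\wt c(H^{(N)})\leq Nb+\max\{A_m,\,N\ell/m\}.
\]
Divide by $N$, let $N\to\infty$, and then let $m\to\infty$. This gives $\zeta(H)\leq s(H)$.

The statements about $\gamma$ follow by adding the identities for $H$ and $\bar H$. By \S\ref{sec:spectral}(i), $s(H)=\A_H(x_+)$ and $s(\bar H)=-\A_H(x_-)$ for orbits $x_\pm$, which have degree one if $H$ is non-degenerate.\qed

\subsection{Proof of Theorem \ref{thm:B}}
First work over $\F_p$. By Proposition \ref{prop:lower}, every non-zero $a\in H^1(\Sigma;\F)$ has $c(a,H)\geq-\zeta(\bar H)$. We also have $c(a,H)\leq\zeta(H)$. Otherwise, by duality, a cocycle for $\bar H$ of action less than $-\zeta(H)$ would pair non-trivially with $a$, contrary to the same proposition.

So the degree-one cocycles of action at most $\zeta(H)$ map onto $H^1(\Sigma;\F)$, and those of action less than $-\zeta(\bar H)$ map to zero. Therefore at least $2g$ orbits of degree one have action in $[-\zeta(\bar H),\zeta(H)]$. It follows that
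\[
\gamma(\phi^k)\geq k\big(\zeta(H)+\zeta(\bar H)\big)\geq k\Delta(\phi).
\]
The norm $\gamma$ depends only on the characteristic of the field. If $\phi^k$ is non-degenerate, its integral Floer complex is finitely generated, so $\gamma(\phi^k)$ is the same over $\mathbb Q$ as over $\F_p$ for large $p$. Since $\Delta$ is continuous on the set of non-degenerate maps, the inequality holds over every field.

A generic $H$ has $\Delta(\phi)>0$, because $2g\geq2$. This proves density. By conjugation invariance, $\gamma(\phi^k\psi^{-k})\leq k\gamma(\phi\psi^{-1})$, so $\inf_k\gamma(\phi^k)/k$ is $1$-Lipschitz in the spectral metric. This proves openness in the spectral and Hofer topologies. Openness in the $C^0$ topology follows from the $C^0$-continuity of $\gamma$ on surfaces \cite{Sey}.\qed

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

\subsection{The inequality}
We may assume that $k>1$ and that $H$ is generic. We use $Q$ with $N=k$. Put $c=\wt c(H)$. By \eqref{eq:duality} there is a cocycle $\xi\in\CF^2(\bar H;K)$ of action $-c$ that represents $\pt$. It is exact in $\CF(\bar H;L)$. Choose a primitive $\theta\in\CF^1(\bar H;L)$ of least possible action, and call this action $-b$.

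Step 1. The cochain $\theta$ represents $u_\infty$. By Corollary \ref{cor:nonzero}, the finite cocycle $dQ(\theta)$ represents a non-zero multiple of $\pt$. By \eqref{eq:dQ},
\begin{equation}\label{eq:endpoint}
\A(dQ\theta)\leq-(k-1)b-c.
\end{equation}
Hence \eqref{eq:duality} gives
\begin{equation}\label{eq:first}
c\leq\wt c(H^{(k)})-(k-1)b.
\end{equation}

Step 2. As $\xi$ has no primitive of action less than $-b$, it does not vanish on the kernel of the map \eqref{eq:Z}, formed with the present $b$. So there is $D\in\CF^0(H;K)$ such that $\sigma=dD$ has action at most $b$ and $\langle\sigma,\theta\rangle=\pm\langle D,\xi\rangle\neq0$. Only the lifts of the unique orbit of action $b$ contribute to $\langle\sigma,\theta\rangle$. Likewise, only orbits of action $kb$ contribute to $\langle Q\sigma,Q\theta\rangle$. Proposition \ref{prop:leading}, applied to $H$ and to $\bar H$, therefore gives
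\[
\langle Q\sigma,Q\theta\rangle=\pm\langle\sigma,\theta\rangle\neq0.
\]
The finite cocycle $Q\sigma$ is exact. By Lemma \ref{lem:depth}, $Q\sigma=dv$ with $v$ finite and $\A(v)\leq kb+\wt\gamma(\phi^k)$. Then $\langle v,dQ\theta\rangle\neq0$, so \eqref{eq:pairing} and \eqref{eq:endpoint} give
\begin{equation}\label{eq:second}
c\leq b+\wt\gamma(\phi^k).
\end{equation}

Step 3. Adding $k-1$ times \eqref{eq:second} to \eqref{eq:first} eliminates $b$:
\[
k\,\wt c(H)\leq\wt c(H^{(k)})+(k-1)\wt\gamma(\phi^k).
\]
Adding the same inequality for $\bar H$, we obtain $k\wt\gamma(\phi)\leq(2k-1)\wt\gamma(\phi^k)$.

\subsection{Optimality}
Let $k\geq2$ be any integer. Choose two disjoint Darboux disks of area $3A$, and let $B_1$, $B_2$ be the concentric disks of area $A$. Fix $0<\eta<A/20$. Each $B_i$ is displaced inside its larger disk by a Hamiltonian with values in $[0,A+\eta]$. By \S\ref{sec:spectral}(iii),
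\begin{equation}\label{eq:displace}
c_+(F)\leq A+\eta\quad\text{for every $F$ supported in }B_1\cup B_2.
\end{equation}

Let $\mu=\pi|z|^2$ on each disk. Choose a smooth function $\beta(\mu)$ that equals $1$ for $\mu\leq A-2\eta$ and $0$ for $\mu\geq A-\eta$. In between, let it be strictly decreasing, first concave and then convex. Choose $\chi(\mu)$ equal to $1$ for $\mu\leq A-\eta$ and to $0$ for $\mu\geq A-\eta/2$, and strictly decreasing in between. With $\lambda=4A$ and $h=(A-2\eta)/k$, put
\[
H=\lambda\beta\ \text{ on }B_1,\qquad H=h\chi-\lambda\beta\ \text{ on }B_2,\qquad H=0\ \text{ elsewhere}.
\]
The non-constant orbits of a radial Hamiltonian $F(\mu)$ lie where $F'\in\Z\setminus\{0\}$, and their action is $F-\mu F'$.

For $0<\tau\leq1$, the spectrum of $\tau H$ therefore avoids the non-empty interval $(\tau h,\min\{\tau\lambda,A-2\eta\})$. For small $\tau$ we have $\wt c(\tau H)=\tau\lambda$. By continuity and spectrality, $\wt c(H)\geq A-2\eta$.

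Next consider $-\tau H$. Its positive actions are $\tau(\lambda-h)$ and numbers of the form $-\tau h+\tau\lambda\beta(\mu)+j\mu$, where $j=-\tau\lambda\beta'(\mu)$ is a positive integer. If $j\geq2$, such a number is at least $2A-4\eta-\tau h$. If $j=1$, then $\tau\lambda\beta(\mu)\leq\eta$ on the convex part of $\beta$, and $\tau\lambda\beta(\mu)\geq\tau\lambda-\eta$ on the concave part. So the positive spectrum lies in
\[
[A-2\eta-\tau h,\ A-\tau h]\ \cup\ \big[\min\{\tau(\lambda-h),\,2A-4\eta-\tau h\},\ \infty\big).
\]
For small $\tau$ we have $\wt c(-\tau H)=\tau(\lambda-h)$. For $0<\tau\leq1$ the spectrum has a gap above zero, so $\wt c(-H)\geq A-2\eta-h$.

For $1\leq\tau\leq k$, the spectrum avoids the interval $(A-\tau h,\,2A-4\eta-\tau h)$. At $\tau=1$ the number $c_+(-\tau H)$ lies below this interval, by \eqref{eq:displace} and the inequality $A+\eta<2A-4\eta-h$. By continuity it stays below, so $c_+(-kH)\leq A-kh=2\eta$. Finally, $c_+(kH)\leq A+\eta$ by \eqref{eq:displace}. Altogether
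\[
\wt\gamma(\phi)\geq\frac{2k-1}{k}(A-2\eta),\qquad\gamma(\phi^k)\leq A+3\eta,
\]
and letting $\eta\to0$ completes the proof.\qed

\end{document}
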